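\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title[A content bound and the Baker--Schmidt problem]{A Hausdorff Content Bound for Limsup Sets on Manifolds and the Generalized Baker--Schmidt Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83, 28A78 (11K60, 11H06, 11J13)}

\begin{document}

\begin{abstract}
We bound from above the Hausdorff content of the set where some integer combination of given smooth functions is small together with its first derivatives. The bound is expressed through the number of available combinations, and its exponents are sharp.

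The main application is the convergence half of the generalized Baker--Schmidt problem: a Jarn\'ik-type theorem for dual Diophantine approximation on every nondegenerate manifold, which allows weights and an inhomogeneous term. Together with the known divergence half, it gives a zero-infinity law for Hausdorff measures. In particular, on a nondegenerate $m$-dimensional submanifold of $\R^n$, the points that are dually approximable with exponent $v>n$ form a set of dimension $m-1+\frac{n+1}{v+1}$. We also obtain zero-infinity laws for integer polynomials of any given degree and for multiplicative approximation.

The proof of the content bound is elementary. It follows the number of lattice points in a shrinking convex set along a tree of intervals.
\end{abstract}

\maketitle

\section{Introduction}

Consider an open set $U\subset\R^m$, a map $f:U\to\R^n$ and a function $\theta:U\to\R$. Every function $\Psi:\Z^n\setminus\{0\}\to[0,\infty)$ then determines a \emph{limsup set}
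\[
W(f,\theta,\Psi):=\{x\in U:\ \|q\cdot f(x)+\theta(x)\|<\Psi(q)\text{ for infinitely many }q\in\Z^n\},
\]
where $\|\cdot\|$ is the distance to the nearest integer. Finding the size of these sets is the basic problem of dual Diophantine approximation on manifolds.

There are general tools for showing that a limsup set is large. The Mass Transference Principle of Beresnevich and Velani \cite{BV} passes from Lebesgue measure to Hausdorff measures. Eriksson-Bique \cite{EB} derived and extended it by means of a lower bound for the Hausdorff content of limsup sets in complete metric spaces. These tools say nothing in the opposite direction, and on curved manifolds that direction is the difficult one. A function $p+q\cdot f+\theta$ may come close to having a multiple root, and it is then small on a much larger set than usual. Our main theorem is an \emph{upper} bound for Hausdorff content which accounts for all such functions. It has the following applications.

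\begin{enumerate}
\item \textbf{The convergence half of the generalized Baker--Schmidt problem.} If $f$ is nondegenerate, $\Psi$ is monotone in each variable, $0<s\le1$ and $\sum_q|q|^{1-s}\Psi(q)^s<\infty$, then $W(f,\theta,\Psi)$ has zero $(m-1+s)$-dimensional Hausdorff measure. For $s<1$ this had been proved for planar curves \cite{Huang} and for some manifolds with second order curvature conditions \cite{HSS,HS}.
\item \textbf{A zero-infinity law and a dimension formula on all nondegenerate manifolds.} The divergence half is known from \cite{BDV,BBV}, so the Hausdorff measure is now determined. For $\Psi(q)=|q|^{-v}$ with $v>n$, the dimension is $m-1+\frac{n+1}{v+1}$. To our knowledge, this formula was open even for general analytic nondegenerate curves in $\R^3$.
\item \textbf{A Jarn\'ik-type theorem for integer polynomials.} Bernik \cite{Bernik} proved the conjecture of Baker and Schmidt \cite{BS} on the dimension of the set of numbers at which integer polynomials of degree at most $n$ are very small. We give a new proof of his theorem, and find the Hausdorff measure for every $n$.
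\item \textbf{A zero-infinity law for multiplicative approximation.} Here $\Psi$ depends on the product of the coordinates of $q$, and again the manifold is only assumed to be nondegenerate.
\end{enumerate}

We begin with the content bound, and state the applications in Section \ref{sec:app}. Given a curve $\gamma:J\to\R^d$ and a vector $a\in\R^d$, write $F_a(t)=a\cdot\gamma(t)$. The smallness of $F_a$ and of its derivatives is measured by numbers
\begin{equation}\label{eq:deltas}
\delta_j=r_{j+1}r_{j+2}\cdots r_l\quad(0\le j<l),\qquad\delta_l=1,\qquad\text{where }0<r_1\le r_2\le\dots\le r_l\le1.
\end{equation}
These are the bounds satisfied, up to constants, by the derivatives of a monic polynomial at a point whose distances to the roots are $r_1,\dots,r_l$. The $s$-dimensional Hausdorff content is denoted by $\cH^s_\infty$; see Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
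Let $J$ be a compact interval, let $\gamma:J\to\R^d$ be of class $C^l$ with $l\ge1$, and let $s\in(0,1]$ and $\kappa,\eps>0$. There is a constant $C=C(\gamma,l,s,\kappa,\eps)$ with the following property.

Let $\Lambda\subset\R^d$ be a lattice, let $K$ be a compact symmetric convex subset of the closed unit ball, and put $N=\#(K\cap\Lambda)$. Let $\delta_0,\dots,\delta_l$ be as in \eqref{eq:deltas}, and put $\delta=\delta_0\delta_1\cdots\delta_{l-1}$. Denote by $E$ the set of $t\in J$ for which some $a\in K\cap\Lambda$ satisfies
\begin{equation}\label{eq:defE}
|F_a^{(j)}(t)|\le\delta_j\quad\text{for }0\le j<l,\qquad\text{and}\qquad\max_{0\le j\le l}|F_a^{(j)}(t)|\ge\kappa.
\end{equation}
Then
\[
\cH^s_\infty(E)\le C\left(N\delta^{\,s-\eps}\right)^{\frac{2}{l(l+1)}}.
\]
\end{theorem}

Thus the content is small once $s$ exceeds $\log N/\log(1/\delta)$. Each derivative that is required to be small makes $\delta$ smaller and lowers this threshold. The applications rest on this gain.

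\begin{remark}
Both the outer exponent and the threshold are sharp. For the exponent, take $\gamma(t)=t^l/l!$ on $[0,1]$, $\Lambda=\Z$, $K=[-1,1]$, $\kappa=1$ and $r_1=\dots=r_l=r$. Then $N=3$, $\delta=r^{l(l+1)/2}$ and $E\supset[0,r]$. A lower threshold in the case $r_2=\dots=r_l=1$ would contradict the lower bound for the dimension in Corollary \ref{cor:law}.
\end{remark}

When only simple roots occur, the theorem is a matter of counting.

\vspace{.1cm}
\noindent\hrulefill
\vspace{.1cm}

\noindent\textbf{Case of simple roots:} Let $l=1$ and $\delta<\kappa$, so that \eqref{eq:defE} says $|F_a(t)|\le\delta$ and $|F_a'(t)|\ge\kappa$. Cut $J$ into a bounded number of pieces on which $\gamma'$ varies by at most $\kappa/2$. In each piece, the solutions $t$ belonging to one vector $a$ lie in an interval of length $4\delta/\kappa$. There are $N$ vectors, and so $\cH^s_\infty(E)\le CN\delta^s$.

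\vspace{.1cm}
\noindent\hrulefill
\vspace{.1cm}

For a root of multiplicity $k$ the intervals are far longer, and this count is useless. Instead, we descend a tree of intervals towards a point $t\in E$, and keep track of those lattice points $a$ whose function $F_a$ is still small enough to be responsible for a nearby point of $E$. At each level there are two possibilities.

In the \textbf{narrow case}, the set $E$ meets only a few children of the current interval, and the covering costs almost nothing. In the \textbf{broad case}, there are $k+1$ well separated points $t_0,\dots,t_k$ of $E$ in the interval. Their functions look like multiples of $(\,\cdot-t_0)^k,\dots,(\,\cdot-t_k)^k$, and these span all polynomials of degree at most $k$. Hence the $k$ conditions on $F_a,F_a',\dots,F_a^{(k-1)}$ are independent \emph{on the span of the remaining lattice points}, however degenerate that subspace may be. Shrinking the interval by a factor $\rho$ then reduces the number of lattice points by about $\rho^{k(k+1)/2}$. We start with $N$ lattice points, so there cannot be many broad levels. The scale at which we stop and cover depends on the point $t$. This is the reason for working with content, as in \cite{EB}, and not with covering numbers at a fixed scale.

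\vspace{.3cm}
\noindent\textbf{Origin of the ideas:} For $s=1$, estimates of this kind are due to Kleinbock and Margulis \cite{KM} and to Bernik, Kleinbock and Margulis \cite{BKM}. They have other exponents and no loss of $\eps$, and their proofs also follow rational subspaces through the scales. Sorting functions by the distances between their roots goes back to Sprind\v zuk \cite{Spr} and Bernik \cite{Bernik}. The broad and narrow cases are borrowed from Bourgain and Guth \cite{BG}. The separate treatment of large and small gradients in Section \ref{sec:conv} is standard \cite{BKM,Ber}.

\section{Applications of the Theorem}\label{sec:app}

\subsection{The generalized Baker--Schmidt problem}

Let $f(t)=(t,t^2,\dots,t^n)$, $\theta=0$ and $\Psi(q)=|q|^{-v}$ with $v>n$, where $|q|=\max_i|q_i|$. Sprind\v zuk \cite{Spr} proved Mahler's conjecture that $W(f,0,\Psi)$ is a Lebesgue null set. Baker and Schmidt \cite{BS} showed that its dimension is at least $\frac{n+1}{v+1}$ and conjectured equality. Bernik's proof of the conjecture \cite{Bernik} uses resultants, which are not available for other curves.

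The natural setting for these questions is the following. A $C^l$ map $f:U\to\R^n$ is \emph{$l$-nondegenerate} if, at every point of $U$, its partial derivatives of orders $1,\dots,l$ span $\R^n$. For such maps the convergence theory for Lebesgue measure was established in \cite{KM,BKM,Ber}, and with an inhomogeneous term in \cite{BBV}. The generalized Baker--Schmidt problem asks for the Hausdorff dimension and the Hausdorff measure; see \cite{BD,BBV,HSS}. The lower bound for the dimension is due to Dickinson and Dodson \cite{DD}, and the divergence half for Hausdorff measures was proved in \cite{BDV,BBV}.

Upper bounds have remained partial. The dimension was found for planar curves by R.~C.~Baker \cite{RCB}, for manifolds with a curvature condition by Dodson, Rynne and Vickers \cite{DRV}, and for curves with $v$ close to $n$ by Beresnevich, Bernik and Dodson \cite{BBD}. The Hausdorff measure was found for planar curves by Huang \cite{Huang}, for curved hypersurfaces by Hussain, Schleischitz and Simmons \cite{HSS}, and for some further classes of manifolds in \cite{HS}. These are the closest results known to us.

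We call $\Psi$ \emph{monotone} if $\Psi(q)\ge\Psi(q')$ whenever $|q_i|\le|q_i'|$ for all $i$. A \emph{gauge of order $s$}, where $0<s\le1$, is a nondecreasing function $\varphi:(0,\infty)\to(0,\infty)$ such that $\varphi(r)/r$ is nonincreasing and
\begin{equation}\label{eq:order}
\lim_{r\to0}\frac{\log\varphi(r)}{\log r}=s.
\end{equation}
We put $\varphi(0)=0$. The main example is $\varphi(r)=r^s$.

\begin{theorem}\label{thm:conv}
Let $U\subset\R^m$ be open and $l\ge2$. Suppose that $f:U\to\R^n$ is $l$-nondegenerate and that $\theta\in C^l(U)$. Let $\Psi$ be monotone, let $\varphi$ be a gauge of order $s\in(0,1]$, and put $g(r)=r^{m-1}\varphi(r)$. If
\begin{equation}\label{eq:series}
\sum_{q\in\Z^n\setminus\{0\}}|q|\,\varphi\!\left(\frac{\Psi(q)}{|q|}\right)<\infty,
\end{equation}
then $\cH^g(W(f,\theta,\Psi))=0$.
\end{theorem}

\begin{remark}
The statement is local. So the order $l$ may vary from point to point, and nondegeneracy may fail on a set of $\cH^g$-measure zero. In particular, the theorem applies when $U$ is connected, $f$ and $\theta$ are analytic, and $1,f_1,\dots,f_n$ are linearly independent. The problem is sometimes posed for gauges that need not satisfy \eqref{eq:order}. In that generality the conclusion is false, already for the parabola; see Section \ref{subsec:example}.
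\end{remark}

\subsection{The zero-infinity law}

From here on, $\psi:(0,\infty)\to(0,\infty)$ is a nonincreasing function that tends to zero at infinity. We call $\Psi$ a \emph{weighted approximating function} if $\Psi(q)=\psi(\max_i|q_i|^{1/v_i})$ for some such $\psi$ and some $v_i>0$ with $v_1+\dots+v_n=n$. The divergence half reads as follows. The homogeneous case with equal weights is in \cite{BDV}.

\begin{theorem}[Badziahin, Beresnevich and Velani \cite{BBV}]\label{thm:div}
Let $f:U\to\R^n$ be an $l$-nondegenerate immersion with $l\ge2$, let $\theta\in C^2(U)$, and let $\Psi$ be a weighted approximating function. If $0<s<1$ and $\sum_{q\neq0}|q|^{1-s}\Psi(q)^s=\infty$, then $\cH^{m-1+s}(W(f,\theta,\Psi))=\infty$.
\end{theorem}

Theorems \ref{thm:conv} and \ref{thm:div} combine to give the complete answer.

\begin{corollary}\label{cor:law}
Let $f:U\to\R^n$ be an $l$-nondegenerate immersion with $l\ge2$, let $\theta\in C^l(U)$, and let $\Psi$ be a weighted approximating function. For $0<s<1$,
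\[
\cH^{m-1+s}(W(f,\theta,\Psi))=
\begin{cases}
0&\text{if }\sum_{q\ne0}|q|^{1-s}\Psi(q)^s<\infty,\\
\infty&\text{if }\sum_{q\ne0}|q|^{1-s}\Psi(q)^s=\infty.
\end{cases}
\]
In particular, if $\Psi(q)=|q|^{-v}$ and $v>n$, then
\[
\dim W(f,\theta,\Psi)=m-1+\frac{n+1}{v+1}.
\]
\end{corollary}

We do not prove a divergence statement for arbitrary monotone $\Psi$.

\subsection{Polynomials}

Let $H(P)$ be the largest absolute value of a coefficient of the polynomial $P$. Denote by $\mathcal L_n(\psi)$ the set of $t\in\R$ such that $|P(t)|<\psi(H(P))$ for infinitely many $P\in\Z[X]$ of degree at most $n$.

\begin{corollary}\label{cor:poly}
Let $n\ge1$ and $0<s<1$. Then $\cH^s(\mathcal L_n(\psi))$ is zero if $\sum_{h\geq 1}h^{n-s}\psi(h)^s$ converges, and infinite if this series diverges.
\end{corollary}

For $n=1$ this is Jarn\'ik's theorem. For the quadratic case see \cite{Hus,Huang}, and for work on the cubic case see \cite{Pez}. The choice $\psi(h)=h^{-v}$ recovers Bernik's theorem.

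\subsection{Multiplicative approximation}

Put $\Pi(q)=\prod_{i=1}^n\max\{1,|q_i|\}$. Approximation with $\Psi=\psi\circ\Pi$ is the setting of the Baker--Sprind\v zuk conjecture on Lebesgue measure, which was proved in \cite{KM}. Its counterpart for Hausdorff measures is the following.

\begin{corollary}\label{cor:mult}
Let $f:U\to\R^n$ be $l$-nondegenerate with $l\ge2$, and let $0<s<1$. Then $\cH^{m-1+s}(W(f,0,\psi\circ\Pi))$ is zero if $\sum_{h\ge1}h^{1-s}\psi(h)^s$ converges, and infinite if this series diverges. For $\psi(h)=h^{-v}$ with $v>1$, the dimension of the set is $m-1+\frac2{v+1}$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that depends only on the fixed data of the statement being proved. The Lebesgue measure of a set $A$ is $|A|$. Norms are Euclidean, except that $|q|$ is the maximum norm for $q\in\Z^n$.

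For a nondecreasing function $g:(0,\infty)\to(0,\infty)$ with $g(0+)=g(0)=0$, and for $0<\rho\le\infty$, put
\[
\cH^g_\rho(A):=\inf\Big\{\sum_ig(\diam A_i):\ A\subset\bigcup_iA_i,\ \diam A_i\le\rho\Big\}.
\]
The Hausdorff content is $\cH^g_\infty$, and the Hausdorff measure is $\cH^g=\lim_{\rho\to0}\cH^g_\rho$. If $g(r)=r^s$ we write $s$ in place of $g$. Hausdorff dimension is denoted by $\dim$. The content is countably subadditive and has the same null sets as the measure. This gives the usual Borel--Cantelli lemma.

\begin{lemma}\label{lem:BC}
If $\sum_i\cH^g_\infty(A_i)<\infty$, then the set of points that lie in infinitely many $A_i$ has $\cH^g$-measure zero.
\end{lemma}

To pass from curves to manifolds, we use the slicing theorem of Marstrand and Mattila. The form below follows from \cite[Chapter 10]{Mat} and the existence of compact subsets of positive and finite Hausdorff measure \cite[Chapter 8]{Mat}.

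\begin{theorem}\label{thm:slice}
Let $m\ge2$ and $0<\sigma<1$, and let $A\subset\R^m$ be a Borel set with $\dim A>m-1+\sigma$. Then, for almost every unit vector $e$, some line parallel to $e$ meets $A$ in a set of dimension greater than $\sigma$.
\end{theorem}

\subsection{A lattice point lemma}

The next lemma compares the numbers of lattice points in two nested convex sets. Its ingredients are classical facts from the geometry of numbers. The constant does not depend on the lattice or on the subspace $L$.

\begin{lemma}\label{lem:lattice}
Let $\Lambda\subset\R^d$ be a lattice, and let $K'\subset K$ be compact symmetric convex sets such that $K'\cap\Lambda$ and $K\cap\Lambda$ span the same subspace $L$. Let $\pi:\R^d\to\R^{k+1}$ be linear, and suppose that $a_0,\dots,a_k\in K\cap\Lambda$ satisfy $\Delta:=|\det(\pi a_0,\dots,\pi a_k)|>0$. Then
\[
\#(K'\cap\Lambda)\le C_d\,\frac{|\pi(K')|}{\Delta}\,\#(K\cap\Lambda),
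\]
where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\vol$ be the Lebesgue measure on $L$, normalized so that $\Lambda\cap L$ has covolume one.

Choose a basis of $L$ from $K'\cap\Lambda$. The parallelepiped that it spans lies in $dK'$ and contains a measurable fundamental domain for $\Lambda\cap L$. The translates of this domain by the points of $K'\cap\Lambda$ are disjoint and lie in $(d+1)K'\cap L$. Hence
\begin{equation}\label{eq:lat1}
\#(K'\cap\Lambda)\le(d+1)^d\vol(K'\cap L).
\end{equation}
By averaging, some translate of $\Lambda\cap L$ has at least $\vol(\frac12K\cap L)$ points in $\frac12K\cap L$. Subtracting one of these points from all of them gives distinct points of $K\cap\Lambda$. Hence
\begin{equation}\label{eq:lat2}
\vol(K\cap L)\le2^d\,\#(K\cap\Lambda).
\end{equation}

It remains to compare the volumes. Since $\Delta>0$, the map $\pi$ sends $L$ onto $\R^{k+1}$, and $k+1\le d$. Let $\sigma$ be the Haar measure on $L\cap\ker\pi$ whose product with the Lebesgue measure of $\R^{k+1}$ is $\vol$, and put $Z=K\cap L\cap\ker\pi$. Two points of $K'\cap L$ with the same image differ by an element of $2Z$. By Fubini's theorem,
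\[
\vol(K'\cap L)\le2^d\sigma(Z)\,|\pi(K')|.
\]
On the other hand, $K\cap L$ contains $\frac12Z+\frac1{2(k+1)}\sum_{\alpha=0}^k[0,1]a_\alpha$, and so
\[
\vol(K\cap L)\ge(2d)^{-d}\sigma(Z)\,\Delta.
\]
Combining these two estimates with \eqref{eq:lat1} and \eqref{eq:lat2} proves the lemma.
\end{proof}

\section{Proof of the main result}\label{sec:main}

This section is devoted to Theorem \ref{thm:main}. We first split $E$ into classes on which the derivatives have prescribed sizes. These sizes assign a multiplicity and a weight to every scale. We show that the total weight is large, while the total weight of the broad scales is small. The difference between the two yields an efficient covering.

After subdividing and translating, we may assume that $J\subset[0,1)$. Dividing $\gamma$ and $\kappa$ by the same large constant can only enlarge $E$. So we may also assume that $|\gamma^{(j)}|\le1$ for $0\le j\le l$. Then
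\begin{equation}\label{eq:norm}
|F_a^{(j)}(t)|\le1\qquad\text{for all }a\in K,\ t\in J,\ 0\le j\le l.
\end{equation}
Let $\omega$ be the modulus of continuity of $\gamma^{(l)}$, and put
\[
w=\frac{l(l+1)}2,\qquad D=\frac{(l+1)(l+2)}2,\qquad c_l=\prod_{j=0}^l\frac1{j!}.
\]
We fix three positive integers $h$, $b$ and $H$, in this order.
\begin{itemize}
\item The integer $h$ satisfies $(D+1)/h\le\eps/3$.
\item The integer $b$ satisfies $b>\max\{2l,\ 1/\kappa,\ 2\cdot6^{l+1}C_d/c_l\}$ and $w\log_b(2l)\le\eps/3$. Here $C_d$ is the constant of Lemma \ref{lem:lattice}.
\item The integer $H\ge h$ is so large that $\eta:=3b^{-H}+\omega(b^{-H})$ has the following property. If a square matrix of order at most $l+1$ has entries in $[-1,1]$, and each entry is changed by at most $\eta$, then the determinant changes by at most $c_lb^{-D}/2$.
\end{itemize}
None of them depends on $\Lambda$, $K$ or the numbers $\delta_j$. Put $T=\log_b(1/\delta)$.

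\subsection{Multiplicities and weights}

For every $t\in E$, fix a vector $a_t\in K\cap\Lambda$ that satisfies \eqref{eq:defE}, and write $G_t=F_{a_t}$. Define integers $u_0,\dots,u_l$ by $u_l=0$ and
\begin{equation}\label{eq:u}
b^{-u_j-1}<\max\{|G_t^{(j)}(t)|,\delta\}\le b^{-u_j}\qquad(0\le j<l).
\end{equation}
We have $0\le u_j\le T$. Thus $E$ splits into at most $(1+T)^l$ classes according to the vector $(u_0,\dots,u_l)$. We fix one nonempty class $E'$ until the last step of the proof.

For each integer $i\ge0$, called a \emph{level}, put
\[
\mu(i)=\min_{0\le j\le l}(u_j+ij),
\]
and let $k_i$ be the smallest index $j$ that attains the minimum. This is the order of the dominant term in the Taylor expansion of $G_t$ at the scale $b^{-i}$. The sequence $k_i$ is nonincreasing, and $k_i=0$ for $i\ge u_0$. Also $\mu(0)=0$ and $\mu(i+1)\le\mu(i)+k_i$. The \emph{weight} of the level $i$ is
\[
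w_i=\frac{k_i(k_i+1)}2=\sum_{j=0}^{l-1}(k_i-j)_+.
\]

\begin{lemma}\label{lem:total}
We have $\sum_{i<u_0}w_i\ge T-l^2$.
\end{lemma}

\begin{proof}
Fix $0\le j<l$, put $r=r_{j+1}$, and choose the level $i$ with $r/b<b^{-i}\le r$. By \eqref{eq:deltas}, the largest of the numbers $\delta_{j'}r^{j'}$, $0\le j'\le l$, is $\delta_jr^j$. Since $\delta\le\delta_{j'}$, the conditions \eqref{eq:defE} and \eqref{eq:u} give $b^{-u_{j'}}\le b\,\delta_{j'}$ for all $j'$. Therefore
\[
b^{-\mu(i)}=\max_{j'}b^{-u_{j'}-ij'}\le b\,\delta_jr^j\le b^l\,\delta_j\,b^{-ij}.
\]
It follows that
\[
\log_b(1/\delta_j)-l\le\mu(i)-ij\le\sum_{i'<i}(k_{i'}-j)\le\sum_{i'<u_0}(k_{i'}-j)_+.
\]
Summing over $j$ gives the claim.
\end{proof}

Call a level $i$ \emph{regular} if $i\ge H$ and $k_{i-H}=k_{i+H}\ge1$. The sequence $k_i$ jumps at most $l$ times. Hence at most $3lH$ levels of positive weight fail to be regular.

Let $i$ be regular and $k=k_i$. The index $k$ attains the minimum at both levels $i-H$ and $i+H$. Using the first of these for $j>k$, and the second for $j<k$, we get
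\begin{equation}\label{eq:gap}
u_j+ij\ge u_k+ik+H\qquad\text{for all }j\ne k.
\end{equation}
Moreover, the dominant term really has the expected size:
\begin{equation}\label{eq:lead}
b^{-1}\le b^{u_k}|G_t^{(k)}(t)|\le1\qquad\text{for all }t\in E'.
\end{equation}
The upper bound follows from \eqref{eq:u} and \eqref{eq:norm}. If $k<l$, then \eqref{eq:gap} gives $u_0\ge u_k+1$. So $\delta\le b^{-u_k-1}$, and the lower bound follows from \eqref{eq:u}. If $k=l$, then \eqref{eq:gap} gives $u_j\ge1$ for $j<l$. So $|G_t^{(j)}(t)|\le1/b<\kappa$ for these $j$, and \eqref{eq:defE} forces $|G_t^{(l)}(t)|\ge\kappa>1/b$.

\subsection{Broad levels}

An \emph{interval of level $i$} is an interval $[yb^{-i},(y+1)b^{-i})\subset[0,1)$ with $y\in\Z$. It has $b$ children of level $i+1$. We call it \textbf{broad} if more than $2l$ of its children meet $E'$, and \textbf{narrow} otherwise. Let $I_i(t)$ be the interval of level $i$ that contains $t$, and put
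\[
X(t)=\{i:\ 0\le i<u_0,\ I_i(t)\text{ is broad}\}.
\]
The next lemma is the heart of the proof.

\begin{lemma}\label{lem:broad}
For every $t\in E'$,
\[
\sum_{i\in X(t)}w_i\le\log_bN+\frac\eps3\,T+C_1,\qquad\text{where }C_1=w(dh+3lH).
\]
\end{lemma}

\begin{proof}
Fix $t\in E'$. For each level $i$ define
\[
\beta_j(i)=\max_{j\le j'\le l}b^{-u_{j'}-i(j'-j)},\qquad K_i=\{a\in K:\ |F_a^{(j)}(t)|\le3\beta_j(i)\text{ for }0\le j\le l\}.
\]
The sets $K_i$ are compact, symmetric and convex, and they decrease with $i$. Put $N_i=\#(K_i\cap\Lambda)$, and let $L_i$ be the span of $K_i\cap\Lambda$. Then $N\ge N_0\ge N_1\ge\dots\ge1$ and $L_0\supset L_1\supset\cdots$.

Let $t'\in E'\cap I_i(t)$ and $0\le j\le l$. By Taylor's formula at $t'$, there is a point $\xi$ between $t$ and $t'$ with
\begin{equation}\label{eq:taylor}
G_{t'}^{(j)}(t)=\sum_{j'=j}^{l-1}G_{t'}^{(j')}(t')\frac{(t-t')^{j'-j}}{(j'-j)!}+G_{t'}^{(l)}(\xi)\frac{(t-t')^{l-j}}{(l-j)!}.
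\end{equation}
By \eqref{eq:u} and \eqref{eq:norm}, the term of order $j'$ is at most $b^{-u_{j'}-i(j'-j)}/(j'-j)!$ in absolute value. Hence
\begin{equation}\label{eq:member}
a_{t'}\in K_i\cap\Lambda\qquad\text{for all }t'\in E'\cap I_i(t).
\end{equation}

\vskip.3cm
\noindent\textbf{The drop at a broad level:} Let $X'$ be the set of regular levels $i\in X(t)$ with $L_{i+h}=L_i$. We claim that
\begin{equation}\label{eq:drop}
N_{i+h}\le b^{D+1-hw_i}N_i\qquad\text{for }i\in X'.
\end{equation}
Fix $i\in X'$, put $k=k_i$, and define $\pi:\R^d\to\R^{k+1}$ by
\[
(\pi a)_j=b^{u_k+i(k-j)}F_a^{(j)}(t),\qquad0\le j\le k.
\]
Since $i$ is regular and $h\le H$, we have $k_{i+h}=k$. So $\beta_j(i+h)=b^{-u_k-(i+h)(k-j)}$ for $j\le k$. Thus $|(\pi a)_j|\le3b^{-h(k-j)}$ for $a\in K_{i+h}$, and
\begin{equation}\label{eq:box}
|\pi(K_{i+h})|\le6^{l+1}b^{-hw_i}.
\end{equation}

Next we find $k+1$ vectors with independent images. More than $2l$ children of $I_i(t)$ meet $E'$. Using every second one of them, we find points $t_0,\dots,t_k\in E'\cap I_i(t)$ whose mutual distances are at least $b^{-i-1}$. Put
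\[
z_\alpha=b^i(t-t_\alpha),\qquad A_\alpha=b^{u_k}G_{t_\alpha}^{(k)}(t_\alpha).
\]
The numbers $z_\alpha$ lie in $[-1,1]$ and are $1/b$-separated. By \eqref{eq:lead}, we have $1/b\le|A_\alpha|\le1$.

Apply \eqref{eq:taylor} with $t'=t_\alpha$ and $j\le k$, and multiply by $b^{u_k+i(k-j)}$. By \eqref{eq:gap}, the terms of order $j'\ne k$ contribute at most $3b^{-H}$ in total. If $k<l$, the term of order $k$ is exactly $A_\alpha z_\alpha^{k-j}/(k-j)!$. If $k=l$, it differs from this by at most $\omega(b^{-i})\le\omega(b^{-H})$. In both cases,
\[
\left|(\pi a_{t_\alpha})_j-A_\alpha\frac{z_\alpha^{k-j}}{(k-j)!}\right|\le\eta\qquad(0\le\alpha,j\le k).
\]
The main terms form a Vandermonde matrix with rescaled rows and columns. The absolute value of its determinant is
\[
\prod_{\alpha=0}^k|A_\alpha|\ \prod_{j=0}^k\frac1{j!}\ \prod_{\alpha<\alpha'}|z_\alpha-z_{\alpha'}|\ge c_l\,b^{-(k+1)-k(k+1)/2}\ge c_l\,b^{-D}.
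\]
By the choice of $H$, it follows that $|\det(\pi a_{t_0},\dots,\pi a_{t_k})|\ge c_lb^{-D}/2$. In view of \eqref{eq:member} and $L_{i+h}=L_i$, Lemma \ref{lem:lattice} applies to $K_{i+h}\subset K_i$. Together with \eqref{eq:box} and the choice of $b$, it gives \eqref{eq:drop}.

\vskip.3cm
\noindent\textbf{Summing the drops:} The numbers $\log_b(N_i/N_{i+h})$ are nonnegative. Their sum over all $i$ telescopes in each residue class modulo $h$, and so it is at most $h\log_bN$. By \eqref{eq:drop},
\[
\sum_{i\in X'}(hw_i-D-1)\le h\log_bN.
\]
Since $\#X'\le u_0\le T$, we obtain $\sum_{i\in X'}w_i\le\log_bN+\eps T/3$.

The subspaces $L_i$ decrease, so $L_{i+h}\ne L_i$ for at most $dh$ levels $i$. At most $3lH$ levels of positive weight are not regular. Every weight is at most $w$, and hence the levels in $X(t)\setminus X'$ contribute at most $C_1$.
\end{proof}

\subsection{The covering}

\begin{proof}[Proof of Theorem \ref{thm:main}]
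Put
\[
\Gamma=(s-\eps/3)T-\log_bN-C_1-l^2.
\]
For an interval $I$ of level $i\le u_0$, let $x(I)$ be the number of its broad ancestors of levels $0,\dots,i-1$. For $t\in E'$ and $0\le i\le u_0$, put
\[
S_t(i)=si-x(I_i(t)).
\]

\vskip.3cm
\noindent\textbf{Choice of a scale:} Lemmas \ref{lem:total} and \ref{lem:broad} give
\[
\sum_{i<u_0}w_i\big(S_t(i+1)-S_t(i)\big)=s\sum_{i<u_0}w_i-\sum_{i\in X(t)}w_i\ge\Gamma.
\]
The weights are nonincreasing, $w_0\le w$, $w_{u_0}=0$ and $S_t(0)=0$. Summation by parts shows that the left side equals
\[
\sum_{i=1}^{u_0}(w_{i-1}-w_i)S_t(i)\le w\max_{0\le i\le u_0}S_t(i).
\]
Thus there is a first level $i(t)\le u_0$ with $S_t(i(t))\ge\Gamma/w$. The values $S_t(0),\dots,S_t(i)$ depend only on the interval $I_i(t)$. Consequently, the intervals $I_{i(t)}(t)$, $t\in E'$, form a family $\mathcal C$ of pairwise disjoint intervals that covers $E'$. Each $I\in\mathcal C$ satisfies
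\begin{equation}\label{eq:stop}
|I|^s\le b^{-\Gamma/w}\,b^{-x(I)}.
\end{equation}

\vskip.3cm
\noindent\textbf{Cost of the covering:} Assign masses $M(I)$ to the intervals that meet $E'$, starting from $M([0,1))=1$. A child of a broad interval receives the fraction $1/b$ of the mass of its parent. A child of a narrow interval receives the fraction $1/(2l)$. In either case, the children that meet $E'$ receive in total at most the mass of the parent. Hence $\sum_{I\in\mathcal C}M(I)\le1$. Intervals in $\mathcal C$ have level at most $T$, so $M(I)\ge b^{-x(I)}(2l)^{-T}$. By \eqref{eq:stop},
\[
\cH^s_\infty(E')\le\sum_{I\in\mathcal C}|I|^s\le(2l)^T\,b^{-\Gamma/w}\lesssim\delta^{-\eps/(3w)}\left(N\delta^{\,s-\eps/3}\right)^{1/w}.
\]
Finally, the number of classes $E'$ is at most $(1+T)^l\lesssim\delta^{-\eps/(3w)}$. Adding their contents gives $\cH^s_\infty(E)\lesssim(N\delta^{s-\eps})^{1/w}$, as claimed.
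\end{proof}

\section{Applications: The generalized Baker--Schmidt problem}\label{sec:conv}

In this section we prove Theorem \ref{thm:conv}, and we assume its hypotheses throughout. Write
\[
F_{p,q}=p+q\cdot f+\theta\qquad(p\in\Z,\ q\in\Z^n).
\]
Solutions at which $F_{p,q}$ has a large gradient are counted directly, and they account for the series \eqref{eq:series}. Theorem \ref{thm:main} shows that the other solutions produce a set of strictly smaller dimension. This is why its loss of $\eps$ does no harm.

\subsection{Reductions}

Suppose that $\nabla f_i(x)=0$. By nondegeneracy, some derivative of $f_i$ of order between $2$ and $l$ is nonzero at $x$. Taking one of minimal order, we find a partial derivative of $f_i$ which is of class $C^1$, vanishes at $x$, and has nonzero gradient there. Thus the set $\{\nabla f_i=0\}$ lies in a countable union of $C^1$ hypersurfaces (points, if $m=1$). It is $\cH^g$-null because $\varphi(0+)=0$. It therefore suffices to prove that
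\[
\cH^g(W(f,\theta,\Psi)\cap U_0)=0
\]
for a closed cube $U_0\subset U$ on which none of the gradients $\nabla f_1,\dots,\nabla f_n$ vanishes. Implied constants may now depend on $U_0$.

For $\nu=(\nu_1,\dots,\nu_n)\ne0$ with integer entries $\nu_i\ge0$, let $\cQ_\nu$ be the set of $q\in\Z^n$ such that $q_i=0$ when $\nu_i=0$, and $2^{\nu_i-1}\le|q_i|<2^{\nu_i}$ when $\nu_i\geq 1$. These blocks partition $\Z^n\setminus\{0\}$. Put
\[
Q_\nu=2^{\max_i\nu_i},\qquad N_\nu=Q_\nu\cdot\#\cQ_\nu=Q_\nu2^{\nu_1+\dots+\nu_n},\qquad\Psi_\nu=\max_{q\in\cQ_\nu}\Psi(q).
\]
Then $Q_\nu/2\le|q|<Q_\nu$ on $\cQ_\nu$, and $Q_\nu^2\le N_\nu\le Q_\nu^{n+1}$. We claim that
\begin{equation}\label{eq:condensed}
\sum_\nu N_\nu\,\varphi(\Psi_\nu/Q_\nu)<\infty.
\end{equation}
Indeed, suppose that $Q_\nu\ge4$, and put $\nu_i'=(\nu_i-1)_+$. Every $q\in\cQ_{\nu'}$ satisfies $Q_\nu/4\le|q|\le Q_\nu$ and, by monotonicity, $\Psi(q)\ge\Psi_\nu$. Also $\#\cQ_{\nu'}\ge2^{-n}\#\cQ_\nu$, and the map $\nu\mapsto\nu'$ is at most $2^n$-to-one. So \eqref{eq:condensed} follows from \eqref{eq:series}.

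Choose $s_1\in(s,2]$ so close to $s$ that
\[
s_2:=\left(\frac1{s_1}+\frac1{2n+2}\right)^{-1}<s.
\]
The function $\Psi$ is bounded, and \eqref{eq:order} gives $\varphi(r)\ge r^{s_1}$ for small $r$. By \eqref{eq:condensed}, all but finitely many $\nu$ therefore satisfy
\begin{equation}\label{eq:psismall}
\Psi_\nu/Q_\nu\le N_\nu^{-1/s_1}\le Q_\nu^{-1}.
\end{equation}
We discard the other $\nu$, and also those with $\Psi_\nu=0$.

Let $A_\nu$ be the set of $x\in U_0$ for which some $p\in\Z$ and $q\in\cQ_\nu$ satisfy
\[
|F_{p,q}(x)|<\Psi_\nu\qquad\text{and}\qquad|\nabla F_{p,q}(x)|\ge Q_\nu^{1/2}.
\]
Define $B_\nu$ in the same way, but with $|\nabla F_{p,q}(x)|<Q_\nu^{1/2}$. Then
\begin{equation}\label{eq:split}
W(f,\theta,\Psi)\cap U_0\subset\limsup_\nu A_\nu\ \cup\ \limsup_\nu B_\nu.
\end{equation}

\subsection{Large gradients}

\begin{lemma}\label{lem:large}
We have $\cH^g_\infty(A_\nu)\lesssim N_\nu\,\varphi(\Psi_\nu/Q_\nu)$.
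\end{lemma}

\begin{proof}
Write $Q=Q_\nu$. For $q\in\cQ_\nu$, the first and second derivatives of $F_{p,q}$ are $\lesssim Q$ on $U_0$. Let $\lambda$ run through the numbers $2^jQ^{-1/2}$, $j\ge0$, and consider the solutions of
\begin{equation}\label{eq:lambda}
|F_{p,q}(x)|<\Psi_\nu,\qquad\lambda Q\le|\nabla F_{p,q}(x)|<2\lambda Q.
\end{equation}
Only values $\lambda\lesssim1$ occur. By \eqref{eq:psismall}, we have $\Psi_\nu\le1\le\lambda^2Q$. Divide $U_0$ into $\lesssim\lambda^{-m}$ cubes of side comparable to $\lambda$. Choose them so small that each $\nabla F_{p,q}$, $q\in\cQ_\nu$, varies by at most $\lambda Q/(2\sqrt m)$ on every cube. Fix one cube $V$, with center $x_0$.

\vskip.3cm
\noindent\textbf{Number of functions:} If \eqref{eq:lambda} has a solution in $V$, then $|\nabla F_{p,q}(x_0)|\lesssim\lambda Q$ and $|F_{p,q}(x_0)|\lesssim\lambda^2Q$. Let $i_0$ be an index for which $\nu_{i_0}$ is maximal. The coordinates $q_i$ with $i\ne i_0$ can be chosen in $N_\nu/Q^2$ ways. Since $|\nabla f_{i_0}(x_0)|\gtrsim1$, the gradient condition leaves $\lesssim\lambda Q$ values of $q_{i_0}$. The other condition then leaves $\lesssim\lambda^2Q$ values of $p$. Thus $\lesssim\lambda^3N_\nu$ pairs $(p,q)$ are relevant to $V$.

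\vskip.3cm
\noindent\textbf{Content for one function:} For such a pair, $|\nabla F_{p,q}|\lesssim\lambda Q$ on $V$, and one partial derivative has absolute value $\gtrsim\lambda Q$ on all of $V$. Put $r=\Psi_\nu/(\lambda Q)\le\lambda$. Cut $V$ into $\lesssim(\lambda/r)^{m-1}$ columns of width at most $r$ in the direction of that derivative. In each column, the set where $|F_{p,q}|<\Psi_\nu$ has diameter $\lesssim r$. Since $\varphi$ is nondecreasing and $\varphi(r)/r$ is nonincreasing, the content of the solutions in $V$ is
\[
\lesssim(\lambda/r)^{m-1}g(r)=\lambda^{m-1}\varphi(r)\lesssim\lambda^{m-2}\varphi(\Psi_\nu/Q).
\]

Multiplying by the numbers of pairs and of cubes, we see that all solutions of \eqref{eq:lambda} form a set of content $\lesssim\lambda N_\nu\varphi(\Psi_\nu/Q)$. The sum over $\lambda$ is geometric, and the lemma follows.
\end{proof}

\subsection{Small gradients}

\begin{lemma}\label{lem:small}
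We have $\dim(\limsup_\nu B_\nu)\le m-1+s_2$.
\end{lemma}

\begin{proof}
We restrict the functions to lines. The restriction of $f$ to a line may be degenerate, so we first sort the solutions by the directions in which they satisfy the second condition in \eqref{eq:defE}.

\vskip.3cm
\noindent\textbf{Choice of directions:} Let $\partial_e$ be the derivative in the direction of a unit vector $e$. By nondegeneracy and compactness, there is $\kappa_0>0$ such that
\[
\max_{|e|=1}\ \max_{1\le j\le l}|\partial_e^j(q\cdot f)(x)|\ge3\kappa_0|q|\qquad\text{for all }x\in U_0,\ q\in\R^n.
\]
As functions of $e$, these derivatives are Lipschitz with constant $\lesssim|q|$. The derivatives of $\theta$ are bounded. Cover the unit sphere by finitely many nonempty relatively open sets $\Omega$ of sufficiently small diameter. Then, for every $x\in U_0$ and every sufficiently large $q$, one of the sets $\Omega$ satisfies
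\begin{equation}\label{eq:cap}
\max_{1\le j\le l}|\partial_e^jF_{p,q}(x)|\ge\kappa_0|q|\qquad\text{for all }e\in\Omega.
\end{equation}
Let $B_{\nu,\Omega}$ be the Borel set defined as $B_\nu$, with the additional requirement \eqref{eq:cap} on the pair $(p,q)$. Then $\limsup_\nu B_\nu$ is the union of the finitely many sets $B_\Omega:=\limsup_\nu B_{\nu,\Omega}$. Fix $\Omega$ and $s_3\in(s_2,s)$.

\vskip.3cm
\noindent\textbf{Estimate on a line:} Let $\ell=\{x_0+te:t\in\R\}$ be a line with $e\in\Omega$ that meets $U_0$ in more than one point. On $J=\{t:x_0+te\in U_0\}$, consider the $C^l$ curve
\[
\gamma(t)=\big(1,f(x_0+te),\theta(x_0+te)\big)\in\R^{n+2}.
\]
We have $F_{p,q}(x_0+te)=(p,q,1)\cdot\gamma(t)$. Every vector $(p,q,1)$ that occurs in the definition of $B_\nu$ lies in the box
\[
K^*=[-C_2Q_\nu,C_2Q_\nu]\times\prod_{i=1}^n[-2^{\nu_i},2^{\nu_i}]\times[-1,1],
\]
for a suitable constant $C_2\geq 1$. This box contains $\lesssim N_\nu$ integer points. Choose a constant $C_3\ge1$ so that, with $R=C_3Q_\nu$, the box lies in the ball of radius $R$, and $|\partial_e^jF_{p,q}|\le R$ on $U_0$ for $1\le j\le l$ and $q\in\cQ_\nu$.

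We apply Theorem \ref{thm:main} with $\Lambda=R^{-1}\Z^{n+2}$, $K=R^{-1}K^*$, $\kappa=\kappa_0/(2C_3)$ and
\[
\delta_0=N_\nu^{-1/s_1},\qquad\delta_1=Q_\nu^{-1/2},\qquad\delta_2=\dots=\delta_l=1.
\]
These numbers have the form \eqref{eq:deltas}, because $\delta_0\le\delta_1^2$ by \eqref{eq:psismall}. By \eqref{eq:psismall} and \eqref{eq:cap}, the set $E$ of the theorem contains every $t$ with $x_0+te\in B_{\nu,\Omega}$. Since $N_\nu\le Q_\nu^{n+1}$, we have $\delta=\delta_0\delta_1\le N_\nu^{-1/s_2}$. With the exponent $s_3$ and with $\eps=(s_3-s_2)/2$, the theorem gives
\[
\cH^{s_3}_\infty(B_{\nu,\Omega}\cap\ell)\le C_\ell\,N_\nu^{-\tau},\qquad\tau=\frac{s_3-s_2}{s_2\,l(l+1)}>0,
\]
where $C_\ell$ does not depend on $\nu$. The right side is summable over $\nu$, as $N_\nu\ge2^{\nu_1+\dots+\nu_n}$. By Lemma \ref{lem:BC}, we get $\dim(B_\Omega\cap\ell)\le s_3$.

\vskip.3cm
\noindent\textbf{Conclusion:} If $m=1$, we have shown that $\dim B_\Omega\le s_3$. If $m\ge2$, the set $\Omega$ has positive measure, and every line with direction in $\Omega$ meets $B_\Omega$ in dimension at most $s_3$. Theorem \ref{thm:slice} then gives $\dim B_\Omega\le m-1+s_3$. Letting $s_3\to s_2$ completes the proof.
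\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By \eqref{eq:condensed} and Lemmas \ref{lem:large} and \ref{lem:BC}, the set $\limsup_\nu A_\nu$ is $\cH^g$-null. Choose $s_3\in(s_2,s)$. By \eqref{eq:order}, we have $g(r)\le r^{m-1+s_3}$ for small $r$. So Lemma \ref{lem:small} shows that $\limsup_\nu B_\nu$ is $\cH^g$-null as well. The theorem now follows from \eqref{eq:split}.
\end{proof}

\section{Applications: Zero-infinity laws}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:law}]
Weighted approximating functions are monotone. So the two cases are Theorem \ref{thm:conv} with $\varphi(r)=r^s$, and Theorem \ref{thm:div}. For $\Psi(q)=|q|^{-v}$, the series is comparable to $\sum_hh^{n-(v+1)s}$. It converges exactly when $s>\frac{n+1}{v+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
The map $f(t)=(t,\dots,t^n)$ is an $l$-nondegenerate immersion of $\R$ for $l=\max\{n,2\}$. Write $P=p+q\cdot f$. Since $H(P)\ge|q|$, the set $\mathcal L_n(\psi)$ is contained in $W(f,0,\Psi)$ for $\Psi(q)=\psi(|q|)$. The series of Corollary \ref{cor:law} for this $\Psi$ is comparable to $\sum_hh^{n-s}\psi(h)^s$. This proves the convergence case.

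If $t\in(0,1)$, $q\ne0$ and $|P(t)|<1$, then $H(P)\le(n+1)|q|$. Thus $\mathcal L_n(\psi)$ contains $W(f,0,\Psi')\cap(0,1)$ for $\Psi'(q)=\psi((n+1)|q|)$. As $\psi$ is monotone, the series for $\Psi'$ diverges when that for $\Psi$ does. Theorem \ref{thm:div} on $U=(0,1)$ gives the divergence case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
The function $\psi\circ\Pi$ is monotone. For $Y\ge1$, we may assume by symmetry that the first coordinate is the largest, and sum over it first. Since $2-s>1$, this gives
\[
\sum_{q\ne0,\ \Pi(q)\le Y}|q|^{1-s}\lesssim\sum_{q'\in\Z^{n-1}}\left(\frac Y{\Pi(q')}\right)^{2-s}\lesssim Y^{2-s}.
\]
Grouping the vectors $q$ by the dyadic size of $\Pi(q)$, we obtain
\[
\sum_{q\ne0}|q|^{1-s}\psi(\Pi(q))^s\lesssim\sum_{j\ge0}2^{j(2-s)}\psi(2^j)^s\lesssim\sum_{h\ge1}h^{1-s}\psi(h)^s.
\]
If the last series converges, Theorem \ref{thm:conv} applies.

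Suppose that it diverges. Let $A$ be the set of $y\in\R$ with $\|hy\|<\psi(h)$ for infinitely many $h\geq 1$. By Jarn\'ik's theorem, which is the case $f(y)=y$ of Theorem \ref{thm:div}, we have $\cH^s(A\cap I)=\infty$ for every open interval $I$. The vectors $q=(h,0,\dots,0)$ show that $W(f,0,\psi\circ\Pi)\supset f_1^{-1}(A)$. By nondegeneracy, $\nabla f_1\ne0$ at some point. Near that point, $f_1$ is the first coordinate of a bi-Lipschitz chart. So $f_1^{-1}(A)$ contains a bi-Lipschitz copy of the product of some $A\cap I$ with an $(m-1)$-dimensional cube. This product has infinite $\cH^{m-1+s}$-measure by Eilenberg's inequality \cite[Chapter 7]{Mat}. The dimension formula follows by taking $\psi(h)=h^{-v}$.
\end{proof}

\subsection{The condition on the gauge}\label{subsec:example}

We finish by showing that \eqref{eq:order} cannot simply be omitted from Theorem \ref{thm:conv}. A growth condition on the gauge also appears in \cite{Hus}. We use the Mass Transference Principle \cite{BV}, see also \cite{EB}, in the following form. Let $\varphi$ be continuous and nondecreasing, with $\varphi(0+)=0$ and with $\varphi(r)/r$ monotone. If $\rho_i\to0$ and $\limsup_iB(t_i,\varphi(\rho_i))$ has full measure in $[0,1]$, then $\limsup_iB(t_i,\rho_i)$ meets $[0,1]$ in a set of $\cH^\varphi$-measure $\cH^\varphi([0,1])$.

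Let $f(t)=(t,t^2)$ and $\theta=0$. Choose integers $Y_j\ge2^j$ recursively, together with
\[
Q_j=2Y_j^2,\qquad\psi_j=Q_j^{-10},\qquad c_j=2^{-j}Q_j^{-3},
\]
so that $Y_j\ge1/c_{j-1}$ for $j\ge2$. Put $\Psi(q)=\psi_j$ for $Q_{j-1}<|q|\le Q_j$, where $Q_0=0$. Define $\varphi(r)=c_1$ for $r\ge\psi_1$, and
\[
\varphi(r)=\min\{c_{j-1},\,c_jr/\psi_j\}\qquad\text{for }\psi_j\le r\le\psi_{j-1},\ j\ge2.
\]
Then $\varphi$ is continuous and nondecreasing, $\varphi(0+)=0$, and $\varphi(r)/r$ is nonincreasing and tends to infinity as $r\to0$. The vectors with $Q_{j-1}<|q|\le Q_j$ contribute at most $9Q_j^3c_j=9\cdot2^{-j}$ to the series \eqref{eq:series}. So the series converges.

Now let $j\ge2$ and $\rho_j=Q_j^{-6}$, and let $y\in\{0,1,\dots,Y_j\}$. If $|t-y/Y_j|<\rho_j$, then
\[
|y^2-2yY_j\,t+Y_j^2\,t^2|=(Y_jt-y)^2<\psi_j,
\]
and $q=(-2yY_j,Y_j^2)$ satisfies $Q_{j-1}<|q|\le Q_j$. Hence the limsup set of the intervals $B(y/Y_j,\rho_j)$ lies in $W(f,0,\Psi)$. On the other hand, $\varphi(\rho_j)=c_{j-1}\ge1/Y_j$, so the intervals $B(y/Y_j,\varphi(\rho_j))$ cover $[0,1]$ for every $j\geq 2$. The Mass Transference Principle gives $\cH^\varphi(W(f,0,\Psi))=\infty$.

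\end{document}
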